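\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Geo}{\operatorname{Geom}}
\newcommand{\pf}{\mathrm{perf}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
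\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}

\title{\textbf{Zariski Topologies of Projective Varieties: Rank-Three Rigidity and Reconstruction over Every Field}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a normal projective variety of dimension at least three, over an arbitrary field, is determined by its Zariski topology up to purely inseparable maps. More precisely, every homeomorphism between two such varieties comes from an isomorphism of their perfections, and hence from an isomorphism of schemes in characteristic zero. This settles the reconstruction problem of Koll\'ar, Lieblich, Olsson and Sawin for normal projective varieties in every dimension $n\ge3$. The statement is false for $n=2$. The main ingredient is a rigidity theorem for algebraic dependence: a field extension of transcendence degree at least three is determined, up to perfect closure, by its algebraic matroid. The theorems of Evans--Hrushovski and Gismatullin require degree five, and three is optimal. We connect the two problems by showing that homeomorphisms preserve pencils of divisors.
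\end{abstract}

\section{Introduction}\label{sec:intro}

A scheme is a topological space together with a sheaf of rings. For a curve, the space records only a cardinality. In higher dimension it records how all subvarieties meet, and one may ask whether these incidences already determine the sheaf. Koll\'ar, Lieblich, Olsson and Sawin proved that they do for normal projective varieties of dimension at least four in characteristic zero~\cite{KLOS}. They also treated lower dimensions over special fields, and asked what happens in the remaining dimensions and in positive characteristic.

Two obstructions appear in characteristic $p$. First, purely inseparable maps are homeomorphisms. One can therefore hope to recover only the \emph{perfection} $X^\pf$, which has the same space $|X|$ and is obtained by adjoining all $p$-power roots of the functions on $X$. In characteristic zero we put $X^\pf=X$. Second, Wiegand and Krauter showed that the projective planes over $\overline{\mathbb F}_p$ and $\overline{\mathbb F}_q$ are homeomorphic for all primes $p,q$~\cite{WK}.

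Castle and O'Gorman obtained reconstruction in every characteristic, also for quasi-projective varieties, over uncountable algebraically closed fields~\cite{CO}. Table~\ref{tab:known} lists the earlier results known to us. They do not cover general threefolds over $\overline{\mathbb Q}$, nor general varieties of any dimension over $\mathbb F_p$, $\overline{\mathbb F}_p$ or $\mathbb F_p(t)$.

\begin{table}[ht]
\centering
\caption{Reconstruction of normal projective varieties from their Zariski topology.}
\label{tab:known}
\small
\begin{tabular}{@{}lcl@{}}
\toprule
Base field & Dimension & Source\\
\midrule
characteristic zero & $\ge4$ & \cite{KLOS}\\
finitely generated over $\mathbb Q$ & $\ge3$ & \cite{KLOS}\\
uncountable, characteristic zero & $\ge2$ & \cite{KLOS}\\
uncountable, algebraically closed & $\ge2$ & \cite{CO}\\
\midrule
arbitrary & $\ge3$ & Theorem~\ref{thm:main}\\
\bottomrule
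\end{tabular}
\end{table}

\begin{theorem}[Topological reconstruction]\label{thm:main}
Let $X$ and $Y$ be normal integral projective schemes over arbitrary fields, with $\dim X\ge3$. Every homeomorphism $\Phi:|X|\to|Y|$ underlies an isomorphism of schemes
\[
X^\pf\cong Y^\pf .
\]
The isomorphism is unique in characteristic zero, and unique up to a power of Frobenius in positive characteristic.
\end{theorem}

The two fields are not assumed to have the same characteristic. By the example of Wiegand and Krauter, the bound on the dimension cannot be lowered.

We deduce the theorem from a statement about matroids. The \emph{geometry} $\Geo(K/k)$ of a field extension has as points the relative algebraic closures $[x]$ of the fields $k(x)$, for $x\in K$ transcendental over $k$. Three points $[x],[y],[z]$ are \emph{collinear} if $\trdeg_kk(x,y,z)\le2$. A \emph{collineation} is a bijection that preserves collinearity in both directions.

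\begin{theorem}[Rank-three rigidity]\label{thm:rigid}
Let $K/k$ and $L/l$ be extensions of perfect fields, with $k$ algebraically closed in $K$ and $l$ algebraically closed in $L$. Suppose that $\trdeg_kK\ge3$. For every collineation $\phi:\Geo(K/k)\to\Geo(L/l)$ there is an isomorphism $\sigma:K\to L$ such that
\[
\sigma(k)=l,\qquad \phi[x]=[\sigma x]\quad(x\in K\setminus k).
\]
It is unique in characteristic zero, and unique up to a power of Frobenius otherwise.
\end{theorem}

For transcendence degree at least five, this was proved by Evans and Hrushovski for algebraically closed fields~\cite{EH95} and by Gismatullin in general~\cite{Gis}. In degree two every permutation of the points is a collineation, so degrees three and four were the remaining cases. Topaz has used the degree-five theorem to reconstruct function fields~\cite{Top}. Related theorems in lower degree take the multiplicative group as additional input~\cite{BT,CP}.

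Our proof of Theorem~\ref{thm:rigid} starts from the method by which Khazaei established characteristic rigidity for Gordon's rank-three matroids~\cite{Kha}. He recovers an algebraic group from each cell of the matroid and compares all these groups through a common anchor. His two-translate lemma then shows that adjacent cells give the same coordinate, up to a constant, to a shared point. We apply this method to all the cells $x,y,z,x-y,x-z,y-z$ of a field at once. It yields an additive map $\psi$ from $K$ to a one-dimensional group modulo constants. We then move one point $[t]$ into the base field and compare again. This expresses $\psi(tx)$ as a quasi-endomorphism $\rho(t)$ applied to $\psi(x)$. The map $\rho$ is a ring homomorphism, and $\sigma$ is read off from it. No step involves more than three independent elements.

For Theorem~\ref{thm:main}, the points of the geometry of the function field are the pencils on $X$, so we must show that $\Phi$ preserves pencils. The topological study of pencils, and their recognition by bounding degrees, are taken from~\cite{KLOS}. The difficulty over a countable field is that disjoint divisors covering an open set need not form an algebraic family~\cite{BPS}. On a \emph{projective} surface, however, an infinite family of disjoint curves always comes from a fibration. We construct many surfaces in $X$ that carry three transverse fibrations. On such a surface $\Phi$ controls degrees, and therefore pencils. These surfaces suffice to recognize the pencils on $X$.

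Section~\ref{sec:background} fixes terminology and collects four preliminary lemmas. Section~\ref{sec:surfaces} constructs and studies the test surfaces. Theorem~\ref{thm:rigid} is proved in Section~\ref{sec:rigid}, which is independent of the two preceding sections, and Theorem~\ref{thm:main} in Section~\ref{sec:reconstruction}.

\section{Terminology and background}\label{sec:background}

A \emph{variety} is an integral projective scheme over a field, with a fixed projective embedding. Curves and surfaces are varieties, and degrees are taken over the base field. Until Section~\ref{sec:reconstruction}, base fields are perfect. \emph{Almost all} means all but finitely many. A rational map is \emph{constant} on a subvariety if it sends a dense open subset of it to one closed point.

\subsection{Pencils and vertical divisors}

Let $X$ be a geometrically integral variety over $k$ that is smooth in codimension one, with $\dim X\ge2$. A \emph{pencil} on $X$ is a dominant rational map $g:X\dashrightarrow T$ to a smooth projective curve such that $k(T)$ is algebraically closed in $k(X)$. Pencils are thus the points of $\Geo(k(X)/k)$. A pencil is a morphism outside a set of codimension two. Its \emph{fibres} are the closures of the preimages of closed points of $T$. The generic fibre is geometrically irreducible, so almost all fibres are irreducible.

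A prime divisor is \emph{vertical} if it lies in a fibre, and \emph{horizontal} otherwise. We write $\cV(g)$ for the set of vertical divisors. We use the same notation for a nonconstant function $g$ and the pencil $[g]$. A divisor $D$ is horizontal for the function $g$ exactly when $g$ is a unit at $D$ with transcendental residue.

\begin{lemma}[Pencil dictionary]\label{lem:dictionary}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Each $\cV(g)$ is infinite. Distinct pencils have only finitely many vertical divisors in common.
\item A prime divisor $D$ is horizontal for $g$ if and only if, for every cofinite subset of $\cV(g)$, the union of its members meets $D$ in a dense subset of $D$.
\item Distinct pencils $g_1,g_2,g_3$ are collinear if and only if the following set is dense in $X$: the union of all subvarieties of codimension two that lie in $D_1\cap D_2\cap D_3$ for some $D_i\in\cV(g_i)$.
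\item Let $\cE$ be an infinite set of prime divisors. Suppose that a nonconstant $\bar g\in\bar k(X)$ is constant on every geometric component of every member of $\cE$. Then $\cE\subseteq\cV(g)$ for a pencil $g$ on $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
On a suitable dense open set, functions generating a field of transcendence degree $r$ define a morphism whose nonempty fibres have pure codimension $r$. This gives (i) and (iii). For (ii), a horizontal divisor meets the fibres over any cofinite subset of $T$ in a dense set. A vertical divisor meets the fibres other than its own only in the indeterminacy locus.

In (iv), every Galois conjugate of $\bar g$ has the same property as $\bar g$. By (i), the conjugates all define one pencil on $X_{\bar k}$. Take for $g$ a nonconstant coefficient of the minimal polynomial of $\bar g$ over $k(X)$.
\end{proof}

\subsection{Closed points of curves}

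The next two lemmas replace the counting of geometric points when the base field is not algebraically closed. The first is Schur's classical argument for split primes.

\begin{lemma}[Split fibres]\label{lem:split}
Let $f:\Gamma\to\PP^1_k$ be a nonconstant morphism from a curve. For infinitely many closed points $t$, the number of points of $f^{-1}(t)$ equals the separable degree of $f$.
\end{lemma}
\begin{proof}
We need infinitely many primes of $k[z]$ that split completely in a given Galois extension of $k(z)$. Let $Q\in k[z][w]$ be the minimal polynomial of a nonzero integral generator. A prime splits completely if it divides a value of $Q$ on $k[z]$ and does not divide the discriminant. Put $c=Q(0)$, and let $m$ be any finite product of primes. For large $N$, the polynomial $Q(cmz^N)/c$ is nonconstant and congruent to $1$ modulo $m$. Hence infinitely many primes divide values of $Q$.
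\end{proof}

\begin{lemma}[No isolated disagreement]\label{lem:agree}
Let $C$ be a smooth curve over $l$, and let $a,b:C\to\PP^1_l$ be nonconstant. If $a(y)=b(y)$ as closed points for almost all closed $y\in C$, then this holds for all $y$.
\end{lemma}
\begin{proof}
Let $\mu,\nu$ be the inseparable degrees of $a,b$. Choose a finite set $P\subseteq C$ outside which $a(y)=b(y)$ and the ramification indices are $\mu$ and $\nu$. Suppose that $a(y_0)\ne b(y_0)$. Pick $y_1$ with $a(y_1)\notin a(P)\cup b(P)$. Pick $\theta\in l(z)$ that is regular on $a(P)\cup b(P)$ and vanishes at $a(y_0)$ and $a(y_1)$, but not at $b(y_0)$. Put
\[
A=\theta(a)^\nu,\qquad B=\theta(b)^\mu,\qquad q_m=\frac{A^m-1}{B^m-1},
\]
where $m\ge1$ is invertible in $l$.

Both $\mu$ and $\nu$ are powers of the characteristic exponent. Hence at $y\notin P$ the numerator and denominator of $q_m$ both have order $\mu\nu\operatorname{ord}_{a(y)}(\theta^m-1)$. At $y\in P$ their orders are bounded independently of $m$, because $A,B$ are regular there and $z^m-1$ is separable.

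Thus infinitely many $q_m$ have the same divisor. They all take the value $1$ at $y_1$, so they are one function $q$. Since $q_m-1$ vanishes to order at least $m$ at $y_1$, we get $q=1$. Then $A^m=B^m$ for some $m$, contradicting $A(y_0)=0\ne B(y_0)$.
\end{proof}

\subsection{Hypersurfaces with a prescribed restriction}

Over a finite field we use two Bertini theorems, with density measured among forms of growing degree. Poonen proved the following~\cite[Theorem~1.2]{Poo}. Given a finite subscheme and a disjoint smooth quasi-projective variety, the forms that have a prescribed restriction to the first and cut the second transversally have positive density. Charles and Poonen proved that, for an irreducible variety of dimension at least two over the algebraic closure, the forms that cut it in an irreducible set have density one~\cite[Theorem~1.2]{ChP}.

\begin{lemma}[Prescribed sections]\label{lem:bertini}
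Let $W\subseteq\PP^N_k$ be a closed subscheme. Let $V_1,\dots,V_r$ be subvarieties of positive dimension, each meeting $W$ in a finite set. For all large $d$, every section $w$ of $\cO_W(d)$ is the restriction of a form $f$ of degree $d$ such that:
\begin{enumerate}[label=(\roman*)]
\item $f$ vanishes identically on no $V_j$;
\item if $\dim V_j\ge2$, then $\{f=0\}$ meets each geometric component of $V_j$ in an irreducible set;
\item $\{f=0\}$ cuts $V_1^\sm\setminus W$ transversally.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $k$ is infinite. For large $d$, the section $w$ lifts to a form, and the forms vanishing on $W$ embed $\PP^N\setminus W$. Apply the classical Bertini theorems~\cite[Th\'eor\`eme~6.3]{Jou} to the span of these forms and the lift. In (ii), no component of the intersection lies in the finite set $V_j\cap W$.

Suppose that $k$ is finite, and put $V=\bigcup V_j$. The scheme $V\cap W$ is finite, so after trivializing $\cO(1)$ on it there are only finitely many possible restrictions of $w$. Condition (i) has density one. The two cited theorems therefore give, for all large $d$, a form $f_1$ that satisfies (i)--(iii) and agrees with $w$ on $V\cap W$. The sections $f_1|_V$ and $w$ glue on $V\cup W$. By Serre vanishing, the glued section lifts to a form.
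\end{proof}

\section{Test surfaces}\label{sec:surfaces}

\begin{definition}[Test surface]
A \emph{test surface} is a geometrically integral surface $S$, smooth outside a finite set, that has morphisms $f_1,f_2,f_3:S\to\PP^1$ whose differentials are pairwise independent at the generic point.
\end{definition}

\subsection{Construction}

A surface that contains the base curve of a pencil on a threefold, in a sufficiently general way, is fibred by that pencil. We use three disjoint base curves.

\begin{proposition}[Existence]\label{prop:exist}
Let $X$ be a geometrically integral variety of dimension at least three, smooth outside a closed set $B$ of codimension at least two. Let $E_1,\dots,E_r$ be prime divisors, and let $P$ be a nonempty finite set of closed points outside $B$. Then $X$ contains a test surface $S\supseteq P$ that meets $B$ in a finite set and meets each geometric component of each $E_j$ in an irreducible curve.
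\end{proposition}
\begin{proof}
All forms below are supplied by Lemma~\ref{lem:bertini}. Write $2P$ for the first infinitesimal neighbourhood of $P$ in $X$.

\emph{Reduction to a threefold.}
If $\dim X>3$, take $W=2P$ and prescribe a simple zero at each point of $P$. Take $V_1=X$, and let the other $V_j$ be the given divisors and the positive-dimensional components of $B$. The reduced hypersurface section again satisfies the hypotheses. So assume that $\dim X=3$. Fix $x\in P$ and local parameters $z_1,z_2,z_3$ at $x$.

\emph{Three base curves.}
For $i=1,2,3$ in turn we construct a one-dimensional closed set $Z_i$. Choose a form $t_i$ that has no zero on $P$ and vanishes identically on none of $X$, the $E_j$, or the curves in $B\cup Z_1\cup\dots\cup Z_{i-1}$. Then choose a form $s_i$ of degree $e_i\deg t_i$, with $e_i\ge2$, such that:
\begin{itemize}
\item $s_i/t_i^{e_i}\equiv z_i$ modulo $\mathfrak m_x^2$;
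\item $s_i$ has no zero on the finite set $\{t_i=0\}\cap(B\cup Z_1\cup\dots\cup Z_{i-1})$;
\item $s_i$ vanishes on no component of $X\cap\{t_i=0\}$ or of any $E_j\cap\{t_i=0\}$;
\item $\{s_i=0\}$ cuts $X\setminus B$ transversally.
\end{itemize}
Put $Z_i=X\cap\{s_i=t_i=0\}$, and let $I_i\subseteq\cO_X$ be the ideal generated by $s_i$ and $t_i^{e_i}$. The sets $Z_1,Z_2,Z_3,B,P$ are disjoint, and each $Z_i\cap E_j$ is finite. Choose also a geometrically integral hypersurface section $H\subseteq X$ that is smooth outside $B$, avoids $P$, and meets $B\cup Z_1\cup Z_2\cup Z_3$ in a finite set.

\emph{The surface.}
In every large degree there are forms $a_i,b_i$ with no common zero on $Z_i$, such that $a_i$ has no zero on $H\cap Z_i$. To see this, take two forms of coprime degrees with no zero on $H\cap Z_i$. They have finitely many zeros on $Z_i$. Take two further forms of coprime degrees that avoid these zeros, and use a monomial in each pair.

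Let $W$ be the disjoint union of the three subschemes defined by the $I_i^2$, of $2P$, and of the finite set $H\cap B$. Prescribe a section on $W$ as follows. Modulo $I_i^2$ it is $a_is_i+b_it_i^{e_i}$. It has a simple zero at each point of $P$, and is a unit times $z_1+z_2+z_3$ at $x$. It has no zero on $H\cap B$. Extend it to a form $f$, taking $V_1=H$ and, for the other $V_j$, the given divisors and the curves in $B$.

The scheme $X\cap\{f=0\}$ is smooth at all of its points on $H$. Outside the $Z_i$ this follows from transversality, and on $H\cap Z_i$ it holds because $df=a_i\,ds_i\ne0$. Since $H$ is ample, the singular set is finite. The intersection with $H$ is geometrically irreducible, so every geometric component contains it, and there is only one component. Let $S$ be the reduced scheme.

By Nakayama's lemma, $I_i\cO_S$ is generated by $t_i^{e_i}$ where $a_i\ne0$, and by $s_i$ where $b_i\ne0$. Hence $f_i=s_i/t_i^{e_i}$ is a morphism on $S$. The differentials of the $f_i$ at $x$ are $dz_1,dz_2,dz_3$, subject only to the relation that their sum is zero. They are therefore pairwise independent.
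\end{proof}

\subsection{Disjoint curves and a degree bound}

We use the following case of a theorem of Bogomolov, Pirutka and Silberstein~\cite[Theorem~1.1]{BPS}, which goes back to Totaro over $\mathbb C$~\cite{Tot}. On a smooth projective surface over an algebraically closed field, infinitely many pairwise disjoint curves lie in the fibres of one morphism, with connected fibres, onto a smooth curve.

\begin{lemma}[Disjoint curves]\label{lem:disjoint}
Let $U$ be a dense open subset of a surface $S$. Let $\cC$ be an infinite set of curves meeting $U$, each of which meets only finitely many of the others inside $U$. Assume that $U=S$, or that infinitely many members have geometric components of bounded degree. Then some nonconstant rational function on $S$ is constant on every member that meets $S^\sm$.
\end{lemma}
\begin{proof}
Discard the finitely many members in the singular locus, normalize, and enlarge the base field to the field of constants. We may thus assume that $S$ is normal and geometrically integral. Let $\hat S$ be a resolution of $S_{\bar k}$. Choose infinitely many members that are pairwise disjoint in $U$, with bounded geometric degree in the second case. Lift one geometric component of each to $\hat S$.

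If $U=S$, the lifts are disjoint. In the second case their pairwise intersection numbers are bounded. Whenever infinitely many lifts pass through one point, blow it up and keep only those lifts. This lowers every pairwise intersection number, so the process stops. Now each point lies on finitely many lifts, and each lift has finitely many points outside the preimage of $U$. Hence infinitely many lifts are pairwise disjoint.

The cited theorem gives a fibration of $\hat S$, and infinitely many lifts are entire fibres. A horizontal curve that meets the preimage of $U$ meets almost all fibres there. So every geometric component of a member of $\cC$ is vertical. Lemma~\ref{lem:dictionary}(iv) completes the proof.
\end{proof}

For the rest of this section, $S$ is a test surface over $k$, the variety $S'$ is a surface over $l$, and $\Phi:|S|\to|S'|$ is a homeomorphism. No smoothness is assumed for $S'$. We write $\Gamma'=\Phi(\Gamma)$.

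\begin{proposition}[Degree bound]\label{prop:degree}
There is a constant $c$ such that $\deg\Gamma\le c\deg\Gamma'$ for every curve $\Gamma\subseteq S$.
\end{proposition}
\begin{proof}
We may ignore finitely many curves. Let $f$ be one of the $f_i$. Its closed fibres have at most $c_1$ irreducible components, for some constant $c_1$. Apply Lemma~\ref{lem:disjoint} to the images of these components, with $U=S'$. We obtain a nonconstant function $f'$ that is constant on almost all of them. Write $f'$ as a quotient of forms of degree $e$. Let $U'$ be the part of the smooth locus where the denominator is nonzero.

Suppose that $f$ is nonconstant on $\Gamma$ and that $\Gamma'$ meets $U'$. Then $f'$ is nonconstant on $\Gamma'$, since otherwise one fibre of $f'$ would contain infinitely many curves. For almost all $t$, the image of $\Gamma\cap f^{-1}(t)$ lies in $U'$ and in at most $c_1$ fibres of $f'$. Each such fibre has at most $e\deg\Gamma'$ points on $\Gamma'$. Lemma~\ref{lem:split} gives
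\begin{equation}\label{eq:sep}
\deg_{\mathrm{sep}}(f|_\Gamma)\le c_1e\deg\Gamma'.
\end{equation}

For almost every curve $\Gamma$, the three differentials $df_i$ are pairwise independent at its generic point. At most one of them vanishes on its tangent line. Hence two of the maps, say $f_i$ and $f_j$, are separable on $\Gamma$, and \eqref{eq:sep} bounds the degree of $f_i^*\cO(1)\otimes f_j^*\cO(1)$ on $\Gamma$. This line bundle is big. By Kodaira's lemma, a multiple of it is the sum of the hyperplane class and an effective divisor. The required bound follows for every curve outside that divisor.
\end{proof}

\begin{corollary}\label{cor:finite}
If $k$ is finite, then $l$ is finite.
\end{corollary}
\begin{proof}
Over a finite field, $S$ has finitely many curves of bounded degree. By Proposition~\ref{prop:degree}, so does $S'$. Over an infinite field, hyperplane sections give infinitely many.
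\end{proof}

\subsection{Pencils and their fibres}

Assume now that $k$ and $l$ are both finite or both infinite. Let $h:U'\to T'$ be a nonconstant morphism from a dense open subset of $S'$ to a smooth curve. Put $U=\Phi^{-1}(U')$.

\begin{proposition}[Pencils pull back]\label{prop:pullback}
There is a pencil $g:S\dashrightarrow T$ such that a curve $\Gamma$ meeting $U$ is vertical for $g$ if and only if $h$ is constant on $\Gamma'$.
\end{proposition}
\begin{proof}
After composing with a finite map we may take $T'=\PP^1$. Let $\cC$ be the set of curves $\Gamma$ meeting $U$ for which $h$ is constant on $\Gamma'$. Members with different values of $h$ are disjoint in $U$. By Proposition~\ref{prop:degree}, a member whose value is a closed point of degree $m$ has degree $O(m)$. We claim that infinitely many members have geometric components of bounded degree. If $l$ is infinite, take $m=1$.

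Suppose that $l$ is finite and $k=\mathbb F_q$. For large $m$, choose one member above each closed point of degree $m$. There are at least $2^m/(2m)$ of them, and each has $O(m)$ geometric components. Hence some number $e$ of geometric components is shared by $n\ge c'2^m/m^2$ of these members, where $c'>0$ is constant. Their geometric components are defined over $\mathbb F_{q^e}$.

Let $Q$ be a power of $q^e$ with $m^5\le Q\le q^em^5$. By the Weil bound for singular curves~\cite{AP}, each component has at least $Q-O(m^2\sqrt Q)$ points over $\mathbb F_Q$. Only $O(m)$ of these lie outside $U$, so at least $Q/2$ lie in $U$ when $m$ is large. Since $U$ has $O(Q^2)$ points over $\mathbb F_Q$, disjointness gives
\[
c'2^m/m^2\le n=O(Q)=O(q^em^5).
\]
Thus $e$ is at least a positive constant times $m$. The components have degree $O(m/e)=O(1)$, which proves the claim.

Lemma~\ref{lem:disjoint} now gives a pencil $g$ for which all members of $\cC$ are vertical. Conversely, let $\Gamma\notin\cC$ meet $U$. Every closed point of $\Gamma\cap U$ lies on a member of $\cC$. A vertical curve meets the union of the other vertical curves in a finite set, so $\Gamma$ is horizontal.
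\end{proof}

In particular, $h\Phi$ is constant on the closed points of $U$ in each irreducible fibre of $g$. We need the same conclusion for the reducible fibres.

\begin{proposition}[Fibres are not merged]\label{prop:fibres}
Let $\Gamma_1,\Gamma_2$ be curves that meet $U$ and lie in the same fibre of $g$. Then $h$ has the same value on $\Gamma_1'$ and $\Gamma_2'$.
\end{proposition}
\begin{proof}
Suppose not. Composing $h$ with a function on $T'$, we may assume that $T'=\PP^1$, that $h=0$ on $\Gamma_1'$, and that $h\ne0$ on $\Gamma_2'$. Shrink $U'$, keeping both curves, so that it carries a regular function $h_2$ that is nonconstant on each. Let $g_2:S\dashrightarrow T_2$ be the pencil that Proposition~\ref{prop:pullback} attaches to $h_2$.

Both $\Gamma_i$ are horizontal for $g_2$. Hence
\[
\pi=(g,g_2):S\dashrightarrow T\times T_2
\]
is generically finite. It maps both $\Gamma_i$ dominantly to one curve $\{t\}\times T_2$, which is irreducible because $T_2$ is geometrically irreducible. Shrink $U$ and $U'$ again, keeping both curves, so that $\pi$ is a quasi-finite morphism on $U$ and every fibre of $g_2$ meeting $U$ is irreducible.

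Choose closed points $x_i\in\Gamma_i\cap U$ with $\pi(x_1)=\pi(x_2)$. Then $h_2$ has the same value at $\Phi x_1$ and $\Phi x_2$. Replacing $h_2$ by a nonconstant polynomial in $h_2$, we may assume that this value is $0$.

The function $h-h_2$ vanishes at $\Phi x_1$. So there is a curve $C_1$ through $x_1$ such that $h=h_2$ on $C_1'$. Since $\pi$ is nonconstant on $C_1$, at least one of $h,h_2$ is nonconstant on $C_1'$. Hence both are, and both $g$ and $g_2$ are nonconstant on $C_1$.

The closure $R$ of $\pi(C_1\cap U)$ is a Cartier divisor on $T\times T_2$ that contains $\pi(x_2)$. Thus some curve $C_2$ through $x_2$ dominates $R$. For almost every closed $x\in C_2$ there is $y\in C_1\cap U$ with $\pi(y)=\pi(x)$, and the fibres of $g$ and $g_2$ through $x$ are irreducible. For these $x$ we have equalities of closed points
\[
h(\Phi x)=h(\Phi y)=h_2(\Phi y)=h_2(\Phi x).
\]
Both functions are nonconstant on $C_2'$. Lemma~\ref{lem:agree}, applied to the normalization of $C_2'$, gives $h(\Phi x_2)=h_2(\Phi x_2)=0$. This contradicts $h\ne0$ on $\Gamma_2'$.
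\end{proof}

\section{Rank-three rigidity}\label{sec:rigid}

This section proves Theorem~\ref{thm:rigid}. Write $\cl$ for relative algebraic closure over $k$ in $K$. Let $\Omega$ be an algebraic closure of $L$, and let $F$ be the algebraic closure of $l$ in $\Omega$. For a subfield $E\subseteq\Omega$, write $\acl_E$ for algebraic closure over $E$.

If $\phi[x]=[\xi]$, put $F_x=\acl_F(\xi)$. For $x\in k$ put $F_x=F$. Let $F_{x,y}$ be the algebraic closure of $F_xF_y$. Because $\phi$ is a collineation,
\begin{equation}\label{eq:triples}
\trdeg_F F_xF_yF_z=\trdeg_kk(x,y,z)\qquad(x,y,z\in K).
\end{equation}

\subsection{The group input}

We use the one-dimensional group configuration theorem in the following form~\cite[Section~2]{EH91}; see also \cite[Theorem~5.4.5]{Pil} and \cite[Section~2]{BY}.

\begin{theorem}[Group configuration]\label{thm:config}
Let $A_1,A_2,A_3,A_{12},A_{13},A_{23}$ be distinct points of $\Geo(\Omega/F)$. Suppose that the collinear triples are exactly the three triples $A_i,A_j,A_{ij}$ and the triple $A_{12},A_{13},A_{23}$. Then there are a connected one-dimensional algebraic group $G$ over $F$ and $a_1,a_2,a_3\in G(\Omega)$ with
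\[
A_i=\acl_F(a_i),\qquad A_{ij}=\acl_F(a_i-a_j).
\]
\end{theorem}

Some formulations first extend $F$ by independent parameters. Such parameters are the coefficients of the group law and of six plane curves expressing interalgebraicity. They can be specialized to $F$, since $F$ is algebraically closed.

The group $G$ is $\Ga$, $\Gm$ or an elliptic curve. For an algebraically closed field $E$ with $F\subseteq E\subseteq\Omega$, put
\[
M_E=G(\Omega)/G(E).
\]
The field $\acl_E(a)$ depends only on the class of $a$ in $M_E$. An isogeny over $E$ induces an isomorphism of these quotient groups that preserves $\acl_E$. Thus $M_E$ is a vector space over the skew field of fractions $R_E$ of $\operatorname{End}_E(G)$. For $E\subseteq E'$, the projection $M_E\to M_{E'}$ is $R_E$-linear. The possibilities for $R_E$ are classical; see \cite[Section~3]{EH91}.
\begin{itemize}
\item If $G\ne\Ga$, then $R_E=R_F$ is finite-dimensional over $\mathbb Q$.
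\item If $G=\Ga$ in characteristic zero, then $R_E=E$.
\item If $G=\Ga$ in characteristic $p$, then $R_E$ is the skew field of fractions of $E[\tau]$, where $\tau a=a^p\tau$. It embeds in the skew Laurent series field $E((\tau))$.
\end{itemize}
In the last case, an element $\lambda\in R_E$ whose Laurent coefficients lie in $F$ belongs to $R_F$. Indeed, the equation $Q_1\lambda=Q_2$ is $F$-linear in the coefficients of $Q_1,Q_2\in E[\tau]$, so it has a nonzero solution over $F$. In all cases, therefore,
\begin{equation}\label{eq:intersect}
E\cap E'=F\quad\Longrightarrow\quad R_E\cap R_{E'}=R_F.
\end{equation}

The next lemma is the one-dimensional case of the comparison theorem in~\cite{EH91,BY}. Its last sentence is the two-translate rigidity of~\cite{Kha}. We include the short stabilizer proof; compare~\cite{Zie}.

\begin{lemma}[Comparison]\label{lem:compare}
Let $G,G'$ be connected one-dimensional groups over $E$. Let $a,b\in G(\Omega)$ be independent over $E$. Suppose that $a',b'\in G'(\Omega)$ satisfy
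\[
\acl_E(a')=\acl_E(a),\quad \acl_E(b')=\acl_E(b),\quad \acl_E(a'-b')=\acl_E(a-b).
\]
Then there is a group isomorphism $\lambda:G(\Omega)/G(E)\to G'(\Omega)/G'(E)$ that preserves $\acl_E$ and sends the classes of $a,b$ to those of $a',b'$. If $G'=G$, we may take $\lambda\in R_E^\times$. If moreover $a'=a$ in $M_E$, then $b'=b$ in $M_E$.
\end{lemma}
\begin{proof}
The loci over $E$ of $(a,a')$, $(b,b')$ and their difference are irreducible curves $A,B,C$ in $G\times G'$. By independence, $A-B\subseteq C$. Hence $A-\beta=C$ for every $\beta\in B(E)$, and the stabilizer of $A$ contains $B-B$. Its identity component $N$ is therefore one-dimensional, and $A,B$ are translates of $N$ by $E$-points.

The projections from $N$ to $G$ and $G'$ are isogenies, and they induce $\lambda$. If $G'=G$, composing them with an isogeny $G\to N$ shows that $\lambda\in R_E^\times$. Finally, $\lambda a=a\ne0$ forces $\lambda=1$.
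\end{proof}

\begin{corollary}[Uniqueness of additive coordinates]\label{cor:coordinates}
Let $t\in K$ and $E=F_t$. Suppose that $\psi_1,\psi_2:K\to M_E$ are additive and satisfy $\acl_E(\psi_ix)=F_{t,x}$ for all $x$. Then $\psi_2=\lambda\psi_1$ for a unique $\lambda\in R_E^\times$.
\end{corollary}
\begin{proof}
Let $x,y$ be independent over $k(t)$. By \eqref{eq:triples} and Lemma~\ref{lem:compare}, one $\lambda$ works for both $x$ and $y$. It is determined by either of them. Any two elements outside $\cl(t)$ are independent over $k(t)$, or are each independent from a common third element. So $\lambda$ is the same for all of them. Both maps vanish on $\cl(t)$.
\end{proof}

\subsection{One additive coordinate from an anchor}

\begin{proposition}[Additive coordinate]\label{prop:additive}
There are a connected one-dimensional group $G$ over $F$ and an additive map $\psi:K\to M_F$ such that $\acl_F(\psi x)=F_x$ for every $x\in K$.
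\end{proposition}
\begin{proof}
For independent $x,y,z\in K$, Theorem~\ref{thm:config} applies to the cell
\[
F_x,\quad F_y,\quad F_z,\quad F_{x-y},\quad F_{x-z},\quad F_{y-z}.
\]
Fix one cell, and let $G$ be its group. A \emph{label} of $x\in K\setminus k$ is a class $a\in M_F$ with $\acl_F(a)=F_x$. Labelled elements $(x,a)$ and $(y,b)$ are \emph{linked} if $x,y$ are independent and $\acl_F(a-b)=F_{x-y}$. Two rules hold.
\begin{enumerate}[label=(\alph*)]
\item Given $(x,a)$ and $y$, at most one label of $y$ is linked to $(x,a)$.
\item If $(x,a),(y,b)$ are linked and $z\notin\cl(x,y)$, then some label of $z$ is linked to both.
\end{enumerate}
Rule (a) is the last assertion of Lemma~\ref{lem:compare}. For (b), recover a group from the cell of $x,y,z$, and transport its three coordinates to $M_F$ by the same lemma.

The fixed cell supplies linked elements $(u,a)$ and $(v,b)$. We use $(u,a)$ as the anchor. Every $x\notin\cl(u)$ has a unique label $\psi x$ linked to the anchor. Indeed, apply (b) directly if $x\notin\cl(u,v)$, and otherwise first replace $v$ by an element outside $\cl(u,v)$.

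Let $u,x,y$ be independent. By (a) and (b), the labels $\psi x$ and $\psi y$ are linked, and so are $\psi x$ and $\psi(x-y)$. The class $\psi x-\psi y$ is also a label of $x-y$ linked to $\psi x$. Hence $\psi(x-y)=\psi x-\psi y$. Equivalently, $\psi$ is additive on pairs that are independent over $k(u)$.

Now suppose that $x,y,x+y\notin\cl(u)$, but that $x,y$ are dependent over $k(u)$. Choose $w\notin\cl(u,x)$. Then
\[
\psi(x+y)+\psi w=\psi(x+y+w)=\psi x+\psi(y+w)=\psi x+\psi y+\psi w.
\]
So $\psi(x+y)=\psi x+\psi y$ in this case too.

For $z\in\cl(u)$ define $\psi z=\psi(z+w)-\psi w$, where $w\notin\cl(u)$. Two choices $w,w'$ with $w-w'\notin\cl(u)$ give the same value, and any two choices can be compared through a third. The formula $\psi z=\psi(z+w)-\psi w$ now holds for all $z\in K$, provided that $w,z+w\notin\cl(u)$. Since $\cl(u)$ has infinite index in $K$, it follows that $\psi$ is additive on $K$.

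It remains to identify $\acl_F(\psi z)$ for $z\in\cl(u)$. If $z\in k$, then $\psi(z+w)=\psi w$ by (a), so $\psi z=0$. Otherwise choose $w'\notin\cl(u,w)$. The labels $\psi w$ and $\psi(z+w)$ are both linked to $\psi w'$, and $w,z+w,w'$ are independent. By (a) and (b), these two labels are linked to each other. This says that $\acl_F(\psi z)=F_z$.
\end{proof}

\subsection{Multiplication from a change of base}

For $t\in K^\times$, the maps $x\mapsto\psi(x)$ and $x\mapsto\psi(tx)$, taken in $M_{F_t}$, satisfy the hypothesis of Corollary~\ref{cor:coordinates}. So there is a unique $\rho(t)\in R_{F_t}^\times$ with
\begin{equation}\label{eq:rho}
\psi(tx)=\rho(t)\psi(x)\quad\text{in }M_{F_t}\qquad(x\in K).
\end{equation}
Put $\rho(0)=0$. For $s,t\in K$, equation \eqref{eq:rho} gives, in $M_{F_{s,t}}$,
\[
\rho(s+t)\psi x=(\rho(s)+\rho(t))\psi x,\qquad \rho(st)\psi x=\rho(s)\rho(t)\psi x.
\]
As $\trdeg_kK\ge3$, we can choose $x\notin\cl(s,t)$. Then $\psi x\ne0$ in this vector space. Hence $\rho:K\to R_\Omega$ is a ring homomorphism, and it is injective.

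Ingleton's representation by differentials~\cite{Ing} shows that, in characteristic zero, the rank identities \eqref{eq:triples} alone would allow $\psi$ to be a derivation. Surjectivity of $\phi$ excludes this possibility.

\begin{lemma}[Nonconstant multipliers]\label{lem:nonconstant}
If $t\notin k$, then $\rho(t)\notin R_F$.
\end{lemma}
\begin{proof}
Suppose that $t\notin k$ and $\rho(t)\in R_F$. For $y\notin\cl(t)$, the element $\rho(y)=\rho(t+y)-\rho(t)$ lies in $R_{F_y}\cap R_{F_{t+y}}$. By \eqref{eq:intersect} it lies in $R_F$. Such elements $y$ generate $K$ additively, so $\rho(K)\subseteq R_F$.

Consider the biadditive map
\[
(x,y)\longmapsto\psi(xy)-\rho(x)\psi(y)-\rho(y)\psi(x)\in M_F.
\]
By \eqref{eq:rho}, its value lies in both $G(F_x)/G(F)$ and $G(F_y)/G(F)$. It therefore vanishes on independent pairs, and by biadditivity on all pairs. Thus $\psi$ is a $k$-derivation into $M_F$, regarded as a $K$-vector space through $\rho$. If $K$ has characteristic $p$, this gives $\psi(t^p)=0$, although $t^p\notin k$.

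So $K$ has characteristic zero. It is not algebraic over $\mathbb Q$ and embeds in $R_F$, so $G=\Ga$ and $R_F=F$. Take independent $x,y\in K$, and let $a,b\in\Omega$ represent $\psi x,\psi y$. Since $\psi$ is a derivation, it maps $\cl(x,y)$ into the $F$-span of $a,b$ modulo $F$.

Write $\phi[x]=[\xi]$ and $\phi[y]=[\eta]$. The points $[\xi+\eta]$ and $[\xi\eta]$ are images under $\phi$ of points collinear with $[x],[y]$. So each of $\xi+\eta$ and $\xi\eta$ is interalgebraic over $F$ with an $F$-linear combination of $a,b$. Write $d\xi=\xi_a\,da$ and $d\eta=\eta_b\,db$, with $\xi_a\eta_b\ne0$. Comparing differentials gives
\[
\xi_a/\eta_b\in F,\qquad \eta\xi_a/(\xi\eta_b)\in F.
\]
Hence $\eta/\xi\in F$, contradicting independence.
\end{proof}

\subsection{Forcing a field isomorphism}

By Lemma~\ref{lem:nonconstant}, $R_\Omega\ne R_F$, so $G=\Ga$. We construct a field embedding $\sigma:K\to\Omega$ such that
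\begin{equation}\label{eq:sigma}
\acl_F(\sigma t)=F_t\qquad(t\in K).
\end{equation}
In characteristic zero, take $\sigma=\rho$.

In characteristic $p$, let $s,t\in K$ be independent. Let $a\tau^i$ be the lowest term of $\rho(s)\in F_s((\tau))$. Write $\rho(t)=\sum_nb_n\tau^n$, with $b_n\in F_t$. By Lemma~\ref{lem:nonconstant} there is a least $j$ with $b_j\notin F$. This $b_j$ is transcendental over $F_s$. For each $c\in F^\times$, choose an automorphism $\gamma$ of $\Omega$ over $F_s$ with $\gamma b_j=b_j+c$, and let it act on coefficients.

The element $\rho(s)$ commutes with $\rho(t)$ and is fixed by $\gamma$. So it commutes with $\gamma\rho(t)-\rho(t)$, whose lowest term is $c\tau^j$. Comparing lowest terms gives
\[
a\,c^{p^i}=c\,a^{p^j}\qquad(c\in F^\times).
\]
Hence $a^{p^j}=a$ and $i=0$.

This applies to every $s\notin k$, so $\rho(K)\subseteq\Omega[[\tau]]$. Taking constant terms gives a field embedding $\sigma:K\to\Omega$ with $\sigma t\in F_t$. The element $a=\sigma s$ is transcendental over $\mathbb F_p$, so $a^{p^j}=a$ forces $j=0$. Thus $\sigma t=b_0\notin F$ whenever $t\notin k$, and \eqref{eq:sigma} follows.

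\emph{Uniqueness.}
Let $\sigma_1,\sigma_2:K\to\Omega$ be field embeddings that satisfy \eqref{eq:sigma}. Corollary~\ref{cor:coordinates}, with $t=0$, gives $\lambda\in R_F^\times$ such that $\sigma_2x=\lambda\sigma_1x$ in $M_F$ for all $x$. For $t\in K$, compute $\sigma_2(tx)$ in $M_{F_t}$ in two ways, with $x\notin\cl(t)$. This gives
\[
\sigma_2(t)\,\lambda=\lambda\,\sigma_1(t)\quad\text{in }R_{F_t}.
\]
In characteristic zero, $\sigma_2=\sigma_1$. In characteristic $p$, the lowest terms give $\sigma_2(t)=\sigma_1(t)^{p^e}$, where $e$ is the order of $\lambda$ in $\tau$.

\emph{Descent and surjectivity.}
Every $\gamma\in\operatorname{Gal}(\Omega/L)$ preserves $F$ and each $F_t$. So $\gamma\sigma$ also satisfies \eqref{eq:sigma}, and it differs from $\sigma$ by a power of Frobenius. That power is trivial, because the transcendental element $\sigma t$, for $t\notin k$, has a finite Galois orbit. As $L$ is perfect, $\sigma(K)\subseteq L$.

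The same construction for $\phi^{-1}$ gives an embedding $\sigma':L\to K$. The composite $\sigma\sigma'$ induces the identity on $\Geo(L/l)$. By uniqueness it is the identity or a power of Frobenius, so $\sigma$ is surjective. Finally, \eqref{eq:sigma} gives $\sigma(k)=l$. Theorem~\ref{thm:rigid} is proved.\qed

\section{Reconstruction from the Zariski topology}\label{sec:reconstruction}

Let $X$, $Y$ and $\Phi$ be as in Theorem~\ref{thm:main}. Then $\dim Y=\dim X$. Put $k=H^0(X,\cO_X)$, and replace $X$ by its normalization in $k^\pf k(X)$. This is a variety over $k^\pf$. Since $X$ is normal and the extension is purely inseparable, neither $|X|$ nor $X^\pf$ changes. Do the same for $Y$.

We may thus assume that $X$ and $Y$ are normal and geometrically integral over perfect fields $k$ and $l$. Both contain test surfaces. By Corollary~\ref{cor:finite}, applied to $\Phi$ and to $\Phi^{-1}$, the fields $k$ and $l$ are both finite or both infinite.

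\subsection{Pencils are topological}

We recall two classical facts over $\bar k$. First, the Albanese map $\alpha:X^\sm_{\bar k}\to A$ is a morphism to an abelian variety, and
\[
\Pic(X^\sm_{\bar k})/\alpha^*\Pic^0(A)
\]
is finitely generated~\cite[Chapter~VI]{Lang},~\cite{LN}. Second, for $\mathcal M\in\Pic^0(A)$, the complement of the zero section in $\mathcal M$ is a commutative algebraic group, an extension of $A$ by $\Gm$~\cite[Chapter~VII]{Ser}.

\begin{proposition}[Recognition of pencils]\label{prop:global}
For every pencil $h:Y\dashrightarrow T'$ there is a pencil $g$ on $X$ such that almost all members of $\Phi^{-1}\cV(h)$ belong to $\cV(g)$.
\end{proposition}
\begin{proof}
Let $B\subseteq X$ be the union of the singular locus and the preimage of the indeterminacy locus of $h$. It has codimension at least two. Let $\cE$ be the set of preimages of the irreducible fibres of $h$. It is cofinite in $\Phi^{-1}\cV(h)$.

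\emph{A candidate map.}
Since $\cE$ is infinite, there are distinct $E_1,\dots,E_r\in\cE$, with $r\ge1$, and nonzero integers $a_i$ such that $\sum a_iE_i$ is the divisor of a rational section $s$ of $\alpha^*\mathcal M$, for some $\mathcal M\in\Pic^0(A)$. Let $\mathcal G$ be the algebraic group attached to $\mathcal M$, and let $A_0$ be its largest abelian subvariety. On
\[
X^\circ=\bigl(X\setminus(B\cup E_1\cup\dots\cup E_r)\bigr)_{\bar k},
\]
the section $s$ defines a morphism to $\mathcal G$. Let $\gamma:X^\circ\to\mathcal G/A_0$ be the induced map.

The map $\gamma$ is nonconstant. Otherwise $s$ would take values in a complete subvariety of $\mathcal G$. It would then extend, as a map to $\mathcal G$, across the generic points of $E_1$, contradicting $a_1\ne0$.

\emph{Restriction to a test surface.}
Let $E\in\cE$ be different from the $E_i$, and let $\bar E$ be a geometric component of $E$. We show that $\gamma$ has the same value at any two closed points $x,y\in\bar E\cap X^\circ$. By Proposition~\ref{prop:exist}, choose a test surface $S$ through their images in $X$. It meets $B$ in a finite set, and it meets each geometric component of $E,E_1,\dots,E_r$ in an irreducible curve.

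The map $h$ is a nonconstant morphism on $\Phi(S\setminus B)$. Let $g_S:S\dashrightarrow T$ be the pencil given by Proposition~\ref{prop:pullback}. Each irreducible curve $E_i\cap S$ lies in a fibre of $g_S$, say over $t_i$. By Proposition~\ref{prop:fibres}, every component of that fibre lies in $E_i$. Hence $E_i\cap S$ is the entire fibre.

Let $\mu:\hat S\to S_{\bar k}$ be a resolution, an isomorphism outside finitely many points, on which $g_S$ becomes a morphism $\hat g$. The map $\alpha\mu$ extends to a morphism $\hat\alpha:\hat S\to A$, because $\hat S$ is smooth. The divisor of $s$ as a section of $\hat\alpha^*\mathcal M$ has the form
\[
\operatorname{div}(s)=\sum_ir_i\,\hat g^*(t_i)+Z,
\]
where $r_i\in\mathbb Q$ and $Z$ is a $\mu$-exceptional $\mathbb Q$-divisor.

This divisor is numerically trivial, and the first sum is numerically a multiple of a fibre. Intersecting with the pullback of a hyperplane shows that the multiple is zero. So $Z$ is numerically trivial. The intersection form on exceptional curves is negative definite, and therefore $Z=0$.

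\emph{Constancy on the fibres.}
The irreducible curve $\bar E\cap S_{\bar k}$ contains $x,y$. It is vertical and lies over none of the $t_i$. Hence $s$ has neither zeros nor poles on its strict transform, and it maps this complete curve into $\mathcal G$. A complete irreducible curve through the identity generates an abelian subvariety. The image therefore lies in a coset of $A_0$, and $\gamma(x)=\gamma(y)$.

Pull back a rational function on the image of $\gamma$ that is nonconstant. We obtain a nonconstant element of $\bar k(X)$ that is constant on the geometric components of almost all members of $\cE$. Lemma~\ref{lem:dictionary}(iv) gives the required pencil.
\end{proof}

\begin{corollary}\label{cor:collineation}
There is a unique collineation $\phi:\Geo(k(X)/k)\to\Geo(l(Y)/l)$ such that $\Phi\cV(g)=\cV(\phi g)$ for every pencil $g$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:global} to $\Phi$ and to $\Phi^{-1}$. By Lemma~\ref{lem:dictionary}(i), we obtain a unique bijection $\phi$ for which $\Phi\cV(g)$ and $\cV(\phi g)$ differ by a finite set. The criterion in Lemma~\ref{lem:dictionary}(ii) is topological and is unaffected by finite changes, so the two sets are equal. By Lemma~\ref{lem:dictionary}(iii), $\phi$ is a collineation.
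\end{proof}

\subsection{The structure sheaf}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $K=k(X)^\pf$ and $L=l(Y)^\pf$. Passing to perfect closures does not change the geometries. By Corollary~\ref{cor:collineation} and Theorem~\ref{thm:rigid}, there is an isomorphism $\sigma:K\to L$ with $\sigma(k)=l$ and
\begin{equation}\label{eq:vertical}
\Phi\cV(g)=\cV(\sigma g)\qquad(g\in K\setminus k).
\end{equation}

A prime divisor $D\subseteq X$ defines a rank-one valuation $v_D$ of $K$. We claim that $v_D$ and $v_{\Phi D}\circ\sigma$ are equivalent. Otherwise, weak approximation gives $g\in K$ that is a unit at $D$ with transcendental residue and has $v_{\Phi D}(\sigma g)>0$. Then $D$ is horizontal for $g$, while $\Phi D$ is vertical for $\sigma g$. This contradicts \eqref{eq:vertical}.

For every nonempty open $U\subseteq X$, normality gives
\[
\cO_{X^\pf}(U)=\{g\in K:v_D(g)\ge0\text{ for all prime divisors $D$ meeting }U\}.
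\]
The same holds on $Y$. Hence $\sigma$ maps $\cO_{X^\pf}(U)$ onto $\cO_{Y^\pf}(\Phi U)$, compatibly with restriction. Together with $\Phi$, it defines an isomorphism of schemes.

Any isomorphism lying over $\Phi$ identifies the global functions $k$ and $l$ and satisfies \eqref{eq:vertical}. It therefore induces the collineation $\phi$. Uniqueness follows from Theorem~\ref{thm:rigid}.
\end{proof}

Taking global functions recovers the base field.

\begin{corollary}[Projective spaces]
Let $n\ge3$, and let $k,l$ be arbitrary fields. Then $\PP^n_k$ and $\PP^n_l$ are homeomorphic if and only if $k^\pf\cong l^\pf$. In particular, $\PP^3$ over $\overline{\mathbb F}_p$ and $\PP^3$ over $\overline{\mathbb F}_q$ are not homeomorphic for distinct primes $p,q$.
\end{corollary}
\begin{proof}
A homeomorphism identifies the perfections, and hence their rings of global functions. Conversely, $\PP^n_{k^\pf}\to\PP^n_k$ is a homeomorphism.
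\end{proof}

\section{Discussion}

Dimension three enters the argument twice. Geometrically, it leaves room for surfaces that contain the base curves of several pencils and are fibred by them. Algebraically, it supplies an element independent from any two given ones. That element is needed both to compare cells through the anchor and to prove that $\rho$ is a ring homomorphism. Neither theorem holds, as stated, in dimension two.

We do not settle the case of surfaces over countable fields that are not algebraic over a finite field, such as $\overline{\mathbb Q}$ or $\mathbb F_p(t)$. The counterexample of Wiegand and Krauter does not apply there. We also leave open the case of quasi-projective varieties over countable fields. Theorem~\ref{thm:rigid} applies to their function fields without change, but our recognition of pencils depends on complete test surfaces.

\end{document}
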